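\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prp}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{cnstr}[equation]{Construction}
\newtheorem{rec}[equation]{Recollection}
\newtheorem{ntn}[equation]{Notation}
\newtheorem{nul}[equation]{}
\newtheorem*{qst}{Question}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pih}{\hat{\pi}_1}
\newcommand{\Sh}{\widehat{\Pi}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Exit}{Exit}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
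\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\gb}{gb}

\title{Reconstruction at a finite stage}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a normal proper variety with a finite stratification $P$, and write $\Gal(X/P)$ for the profinite exit-path category that classifies $P$-constructible étale sheaves. Barwick, Glasman and Haine asked whether one such finite stage of the Galois category, together with the action of the Galois group of the ground field, suffices to recover $X$. We prove that every sufficiently fine stage does, over any sub-$p$-adic field.

Our main result is that in dimension at least $2$ the Galois action can be discarded. If such an $X$ is a complex variety defined over $\Qbar$ and $P$ is sufficiently fine, then $\Gal(X/P)$ alone determines $X$ up to Galois conjugation. The topological exit-path category, which is a finite combinatorial object, determines $X$ up to complex conjugation. This last property characterizes the varieties defined over $\Qbar$.
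\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Let $X$ be a variety over a field $k$ of characteristic $0$.

\begin{cnstr}
A \emph{stratification} of $X$ is a continuous map from the Zariski space of $X$ to a finite poset $P$. We always ask that the dense stratum be smooth and quasiprojective. A stratification gives rise to the following $\infty$-categories.
\begin{itemize}
\item The profinite stratified shape $\Gal(X/P)$ of \cite[\S12.1]{BGH}. Its representations in $\pi$-finite spaces are the étale sheaves that are lisse on each stratum.
\item If $k=\CC$, the exit-path $\infty$-category $\Exit(X/P)$. Its representations are the sheaves on $X(\CC)$ that are locally constant on each stratum. It is built from finitely many simplices \cite{HPT}.
\end{itemize}
We say that a statement holds \emph{for all sufficiently fine $P$} if there is a finite family of closed subsets of $X$ such that the statement holds whenever each of them is a union of strata.
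\end{cnstr}

The $\Gal(X/P)$ are the finite stages of the Galois category $\Gal(X)$. If $k$ is finitely generated and $X$ is normal, then $\Gal(X)\to BG_k$ determines $X$ \cite[\S14.4]{BGH}. That reconstruction has at its disposal all subvarieties of $X$ and the whole Galois group $G_k$. In \cite[\S0.9]{BGH}, Barwick, Glasman and Haine ask whether a single finite stage would do.

We prove three theorems. The first shows that, in dimension at least $2$ over $\Qbar$, one can pass to a finite stage and also forget the Galois action.

\begin{thm}[Geometric Reconstruction; Theorem \ref{thm:geometric}]\label{lede:geometric}
Let $X$ be a normal proper complex variety of dimension $\geq 2$ that is defined over $\Qbar$. The following holds for all sufficiently fine $P$. If $(X',P')$ is any stratified normal proper complex variety with
\[ \Gal(X'/P')\simeq\Gal(X/P), \]
then $X'$ is isomorphic to a Galois conjugate of $X$.
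\end{thm}

Conjugate stratified varieties have equivalent étale topoi, so the conclusion cannot be improved. Nothing is assumed about the dimension of $X'$ or about the field over which it is defined. The theorem is false for curves, where $\Gal(X/P)$ sees only the genus and the number of marked points.

Before profinite completion, the ambiguity shrinks to complex conjugation.

\begin{thm}[Topological Rigidity; Theorems \ref{thm:topological} \& \ref{thm:converse}]\label{lede:topological}
The following are equivalent for a normal proper complex variety $X$ of dimension $\geq 2$.
\begin{enumerate}
\item The variety $X$ is defined over $\Qbar$.
\item For some stratification $P$, every stratified normal proper complex variety $(X',P')$ with $\Exit(X'/P')\simeq\Exit(X/P)$ is isomorphic, as a variety, to $X$ or to its complex conjugate.
\item The property in \textup{(2)} holds for all sufficiently fine $P$.
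\end{enumerate}
\end{thm}

This is a Belyi theorem in all dimensions $\geq 2$: the varieties defined over $\Qbar$ are exactly those determined by the topology of finitely many of their subvarieties.

With the Galois action restored, curves are included and no ambiguity remains. This answers the question above in characteristic $0$, in the form stated here; see \S\ref{subsec:open} for what it leaves open.

\begin{thm}[Arithmetic Reconstruction; Theorem \ref{thm:arithmetic}]\label{lede:arithmetic}
Let $k$ be a sub-$p$-adic field, for example a finitely generated field of characteristic $0$, and let $X$ be a normal proper $k$-variety of positive dimension. The following holds for all sufficiently fine $P$. For any stratified normal proper $k$-variety $(X',P')$, every equivalence $\Gal(X'/P')\simeq\Gal(X/P)$ over $BG_k$ determines an isomorphism of $k$-varieties $X'\cong X$.
\end{thm}

The reconstruction statements also hold without properness, provided that $X$ and $X'$ are smooth of the same dimension.

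\subsection{Reconstruction with a Galois action}

Voevodsky \cite{Voe} recovered normal varieties over finitely generated fields of characteristic $0$ from their étale topoi. Carlson--Haine--Wolf \cite{CHW} and Carlson--Stix \cite{CS} extended this to seminormal schemes and to many more fields. These results use the entire topos.

Results that use only a homotopy type concern special varieties. Mochizuki \cite{Moc} treats hyperbolic curves, and Schmidt--Stix \cite{SS} treat smooth subvarieties of products of hyperbolic curves; see also \cite{Car}. On the dense stratum, our proof of Theorem \ref{lede:arithmetic} starts from Mochizuki's theorem, as theirs does. What is new there is the passage to an arbitrary, possibly singular, compactification.

\subsection{Reconstruction without a Galois action}

In dimension at least $2$, Bogomolov's program recovers a function field over an algebraically closed field from its absolute Galois group. See \cite{Sil} for the case of $\Qbar$, and \cite{OAI} for the announced general case. Varieties can also be recovered from their Zariski spaces in many cases \cite{KLOS,CO}. All of these theorems use infinitely many divisors.

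Belyi's theorem \cite{Bel} has higher-dimensional analogues phrased in terms of rigid branch loci or Lefschetz pencils \cite{Par,GD}. Conjugate varieties need not be homeomorphic \cite{Ser}, and the constructions of \cite{BCG,GJ} use dessins to produce special surfaces that are topologically distinct from a given conjugate. Theorem \ref{lede:topological} shows that, once stratified, every variety over $\Qbar$ of dimension $\geq2$ behaves in this way.

Our method also has an unstratified consequence. It is a counterpart, without Galois action, of the anabelian open sets of Schmidt--Stix.

\begin{thm}[Theorem \ref{thm:open}]
Every complex variety of dimension $\geq2$ defined over $\Qbar$ contains a dense open subset $U$ with the following property. Any smooth quasiprojective complex variety with the same dimension and the same profinite étale homotopy type as $U$ is a Galois conjugate of $U$.
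\end{thm}

\subsection{Technical overview}

Write $T=\PP^1\smallsetminus\{0,1,\infty\}$ for the \emph{tripod}. The proof has three ingredients.

\begin{enumerate}
\item \emph{The fundamental group recognizes multiplication} (\S\ref{subsec:five}). Suppose that $x$, $y$ and $xy$ all map $U$ to $T$, with $x$ and $y$ algebraically independent. We show that any variety with the same profinite fundamental group carries a distinguished triple of the same form. The inputs are Arapura's theorem on pencils, mixed Hodge theory, and a functional equation that we take from Bogomolov--Tschinkel \cite{BT}. The use of such configurations to recover addition also appears in Pop's work \cite{Pop}.

\item \emph{Finitely many triples encode a ring} (\S\ref{subsec:scaffold}). This is in the spirit of the constructions of von Staudt and Mnëv; see \cite{Vak}. It produces a morphism from the dense stratum of $X'$ to a conjugate of $X$.

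\item \emph{Euler characteristics force the morphism to be an isomorphism} (\S\S\ref{sec:euler}--\ref{sec:gluing}). A nonzero perverse sheaf on $T^N$ has positive Euler characteristic, which leaves no room for missing points or contracted subvarieties. This rests on Gabber--Loeser \cite{GL}. Liu--Maxim--Wang \cite{LMW2} use the same circle of ideas to study morphisms that are homotopy equivalences.
\end{enumerate}

\subsection{Open problems}\label{subsec:open}

Our theorems attach an isomorphism to each equivalence. We do not prove that the equivalence is induced by that isomorphism.

\begin{qst}
In Theorem \ref{lede:arithmetic}, can $P$ be chosen so that every self-equivalence of $\Gal(X/P)$ over $BG_k$ comes from an automorphism of $X$?
\end{qst}

In \cite[\S0.9]{BGH} the question is also phrased as a bijection between morphisms $Y\to X$ and functors $\Gal(Y)\to\Gal(X/P)$ over $BG_k$, for all $Y$. We do not prove such a bijection. Taken literally, it fails as soon as some stratum is an affine hyperbolic curve, because of cuspidal sections. For a proper hyperbolic curve with one stratum, it contains the section conjecture.

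\subsection{Terminology \& notations}

Varieties are separated, of finite type, and geometrically integral. Two normal varieties are \emph{of the same kind} if both are proper, or if both are smooth and they have the same dimension. For $\tau\in\Aut(\CC)$, we write $X^\tau$, $Z^\tau$ and $f^\tau$ for the conjugates of a complex variety, a subset and a function.

We write $\Sh(Q)$ for the profinite étale homotopy type of $Q$, and $\pih$ for the profinite fundamental group. We fix a prime $\ell$ and an embedding $\QQ_\ell\subset\CC$.

A \emph{tripod function} on $U$ is a nonconstant function $f$ such that $f$ and $1-f$ are units on $U$. Two functions are \emph{independent} if they are algebraically independent over $\CC$.

\section{Aide-mémoire on stratified shapes \& classes of units}

In this section we isolate the small part of $\Gal(X/P)$ that the proofs use.

\subsection{Shape equivalences}

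\begin{dfn}
Let $(X,P)$ be a stratified variety. A \emph{cell} is a connected component of a stratum. An open subset is \emph{adapted} if it is a union of cells. A locally closed subset is \emph{adapted} if it is a difference of two adapted open subsets.
\end{dfn}

The cells are the minimal nonempty adapted subsets. The dense stratum is the smallest nonempty adapted open subset.

\begin{dfn}
A \emph{shape equivalence} $\alpha\colon(X',P')\to(X,P)$ consists of the following data.
\begin{itemize}
\item An isomorphism $O\mapsto O'$ between the lattices of adapted open subsets. It extends to a bijection $Q\mapsto Q'$ between adapted subsets.
\item Equivalences $\Sh(Q')\to\Sh(Q)$, for all adapted $Q$, that are compatible with inclusions up to homotopy.
\end{itemize}
\end{dfn}

\begin{lem}\label{lem:shape}
Let $(X,P)$ and $(X',P')$ be stratified $k$-varieties, with dense strata $U$ and $U'$.
\begin{enumerate}
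\item An equivalence $\Gal(X'/P')\simeq\Gal(X/P)$ induces a shape equivalence.
\item If the equivalence lies over $BG_k$, it induces an isomorphism $\pih(U')\cong\pih(U)$ over $G_k$ and a compatible shape equivalence between the base changes to $\bar k$.
\item If $k=\CC$, an equivalence $\Exit(X'/P')\simeq\Exit(X/P)$ induces a shape equivalence that is the profinite completion of compatible homotopy equivalences $Q'(\CC)\simeq Q(\CC)$.
\end{enumerate}
\end{lem}

\begin{proof}
By exodromy \cite[\S10.1]{BGH}, $\Gal(X/P)$ determines the $\infty$-category $\mathcal C$ of $P$-constructible sheaves. The adapted open subsets are the subobjects of the terminal object of $\mathcal C$. For $Q=O\smallsetminus O_1$ with $O_1\subset O$, the constructible sheaves on $Q$ are the objects of $\mathcal C_{/O}$ that become terminal over $O_1$. Finally, $\Sh(Q)$ corepresents the functor that sends a $\pi$-finite space to the sections over $Q$ of the corresponding constant sheaf. All of this is intrinsic to $\mathcal C$ and compatible with restriction, which proves (1).

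For (2), the constructible sheaves on $X_{\bar k}$ form the filtered colimit of the slices $\mathcal C_{/X_{k'}}$ over the finite extensions $k'$ of $k$. For (3), repeat the proof of (1) with constructible sheaves of spaces on $X(\CC)$, using \cite{HPT}.
\end{proof}

\subsection{Classes of units}

From now until \S\ref{subsec:arithmetic} we work over $\CC$, unless another field is named.

\begin{ntn}
For a unit $f$ on $Q$, write $[f]\in H^1(Q,\ZZ)$ for the pullback of the generator of $H^1(\Gm,\ZZ)$. We use the same symbol for its images with other coefficients. With coefficients in $\ZZ_\ell$, it is the Kummer class of $f$.
\end{ntn}

\begin{lem}\label{lem:units}
\begin{enumerate}
\item If $Q$ is connected and $[f]=0$ in $H^1(Q,\QQ_\ell)$, then $f$ is constant.
\item Let $U$ be a dense open subset of a normal variety $O$. Then $H^1(O,\QQ_\ell)\to H^1(U,\QQ_\ell)$ is injective. For a unit $f$ on $U$, the class $[f]$ lies in the image if and only if $f$ is a unit on $O$.
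\end{enumerate}
\end{lem}

\begin{proof}
For (1), restrict to curves: a nonconstant unit on a smooth curve has nonzero class. For (2), the map $\pi_1(U)\to\pi_1(O)$ is surjective. It kills a small loop around a prime divisor of $O$, and the value of $[f]$ on this loop is the order of $f$ along the divisor.
\end{proof}

\begin{nul}\label{nul:betti}
Let $\chi\in H^1(Q,\mu_{\ell^n})$ with $n\geq1$, and put $b_i(Q,\chi)=\dim H^i(Q,\CC_\chi)$. Conjugating the coefficients shows that $b_i(Q,\chi^j)=b_i(Q,\chi)$ for $j$ prime to $\ell$. If $Q_n$ and $Q_{n-1}$ are the torsors under $\mu_{\ell^n}$ and $\mu_{\ell^{n-1}}$ defined by $\chi$ and $\chi^\ell$, it follows that
\[ (\ell^n-\ell^{n-1})\,b_i(Q,\chi)=b_i(Q_n)-b_i(Q_{n-1}). \]
Hence $b_i(Q,\chi)$ is preserved by equivalences of profinite homotopy types and by conjugation of $Q$.
\end{nul}

\section{Recovering functions from the fundamental group}

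In this section $U$ and $U'$ are smooth quasiprojective complex varieties, and $\alpha\colon\pih(U')\to\pih(U)$ is an isomorphism. We write $\alpha^*$ for the induced isomorphism on $H^1(-,\QQ_\ell)$ and for its extension of scalars to $\CC$. In \S\ref{subsec:pencils} we show that $\alpha$ matches the pencils on $U$ and $U'$. We then recover individual functions in \S\ref{subsec:five}, and rings of functions in \S\ref{subsec:scaffold}.

\subsection{Pencils}\label{subsec:pencils}

\begin{rec}[\cite{Del}]
The mixed Hodge structure on $H^1(U)$ has types $(1,0)$, $(0,1)$ and $(1,1)$. The subspace $F^1H^1(U,\CC)$ is the space of logarithmic $1$-forms. We normalize this identification so that $[f]=\dlog f$.
\end{rec}

\begin{dfn}
A \emph{pencil} on $U$ is a surjective morphism $U\to C$, with connected general fiber, onto a smooth curve of negative Euler characteristic. We identify two pencils if they define the same subfield $\CC(C)\subset\CC(U)$.
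\end{dfn}

\begin{nul}\label{nul:pencils}
The subfield $\CC(C)$ is algebraically closed in $\CC(U)$. So for distinct pencils $C_1$ and $C_2$ we have $\CC(C_1)\cap\CC(C_2)=\CC$, and nonzero rational $1$-forms on $C_1$ and $C_2$ are linearly independent over $\CC(U)$. The sub-Hodge structures $H^1(C_1)$ and $H^1(C_2)$ of $H^1(U)$ therefore meet in $0$, since their intersection has $F^1=0$.

A tripod function $f$ factors through a unique pencil $C_f$, obtained by Stein factorization. Independent functions give distinct pencils.
\end{nul}

\begin{rec}[{Arapura \cite[\S V.1]{Ara}}]\label{rec:arapura}
The characters $\chi\colon\pi_1(U)\to\CC^\times$ with $H^1(U,\CC_\chi)\neq0$ form a Zariski closed set. Each of its positive-dimensional irreducible components through the trivial character has the form $\Hom(\pi_1(C),\CC^\times)$ for a pencil $C$.
\end{rec}

\begin{lem}\label{lem:pencils}
There is a bijection $C\mapsto C'$ between the pencils on $U$ and on $U'$ such that $\alpha^*H^1(C,\QQ_\ell)=H^1(C',\QQ_\ell)$.
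\end{lem}

\begin{proof}
A subspace $W\subset H^1(U,\QQ_\ell)$ defines a divisible group of characters through $\QQ_\ell/\ZZ_\ell\cong\mu_{\ell^\infty}$. Call $W$ \emph{jumping} if $H^1(U,\CC_\chi)\neq0$ for all these characters $\chi$. This condition depends only on $\pih(U)$, by the formula in \eqref{nul:betti}.

For a pencil $C$, the subspace $H^1(C,\QQ_\ell)$ is jumping, because $C$ has negative Euler characteristic and $H^1(C,\CC_\chi)$ injects into $H^1(U,\CC_\chi)$. Conversely, let $W\neq0$ be jumping. The Zariski closure of its group of characters is a torus of positive dimension. By Recollection \ref{rec:arapura}, these characters all factor through one pencil $C$, so $W\subset H^1(C,\QQ_\ell)$.

By \eqref{nul:pencils}, the pencils therefore correspond bijectively to the maximal nonzero jumping subspaces.
\end{proof}

There is no reason for $\alpha^*$ to respect Hodge filtrations in general. It does respect them on classes that occur in a three-term relation.

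\begin{lem}\label{lem:log}
Let $C_1,C_2,C_3$ be distinct pencils on $U$. Let $u_i$ be a nonconstant unit on $C_i$, and assume that $u_1u_2u_3$ is constant. Then $\alpha^*[u_i]$ is a logarithmic form on $C_i'$.
\end{lem}

\begin{proof}
Let $K$ be the kernel of $\bigoplus_iH^1(C_i)\to H^1(U)$. It is a mixed Hodge structure, and $F^1K$ is the space of relations $\omega_1+\omega_2+\omega_3=0$ among logarithmic forms.

We claim that $\dim F^1K\leq1$. By \eqref{nul:pencils}, all three terms of a nonzero relation are nonzero. So a second relation has the form $\sum h_i\omega_i=0$ with $h_i\in\CC(C_i)$. Then $(h_1-h_3)\omega_1+(h_2-h_3)\omega_2=0$, so the $h_i$ are equal, hence constant. This proves the claim.

Thus $K$ is either zero, or one-dimensional of type $(1,1)$, or two-dimensional of weight $1$. It contains the nonzero rational class $([u_1],[u_2],[u_3])$, which lies in $F^1$. So $\dim K=1$.

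By Lemma \ref{lem:pencils}, the corresponding kernel $K'$ on $U'$ is also one-dimensional. It is therefore of type $(1,1)$, and so it is contained in $F^1$.
\end{proof}

\subsection{The five-term configuration}\label{subsec:five}

\begin{dfn}\label{dfn:transport}
Let $f$ and $f'$ be tripod functions on $U$ and $U'$, and let $r\in\QQ_\ell^\times$. We say that $\alpha$ \emph{transports $f$ to $f'$ with multiplier $r$} if
\[ \alpha^*[f]=r[f']\qquad\text{and}\qquad\alpha^*[1-f]=r[1-f']. \]
\end{dfn}

\begin{nul}\label{nul:unique}
In this case the ratio of the forms $\alpha^*[1-f]$ and $\alpha^*[f]$ is $f'/(f'-1)$. So $f'$ and $r$ are determined by $f$ and $\alpha$. Moreover, $\alpha$ transports $1-f$ to $1-f'$ and $1/f$ to $1/f'$, with the same multiplier.
\end{nul}

\begin{prp}\label{prp:five}
Let $x$ and $y$ be independent functions such that $x$, $y$ and $xy$ are tripod functions on $U$. Then there are functions $x'$ and $y'$ such that $\alpha$ transports $x$, $y$ and $xy$ to $x'$, $y'$ and $x'y'$, all with the same multiplier.
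\end{prp}

\begin{proof}
Replacing $y$ by $1/y$, we prove the same statement for $x$, $y$ and $x/y$. Then $x-y$ is a unit, so $q=(1-x)/(1-y)$ is also a tripod function. The pencils $C_x$, $C_y$, $C_{x/y}$ and $C_q$ are distinct. Put
\[ \xi_0=\alpha^*[x],\quad\xi_1=\alpha^*[1-x],\quad\eta_0=\alpha^*[y],\quad\eta_1=\alpha^*[1-y],\quad\zeta=\alpha^*[x-y]. \]
Apply Lemma \ref{lem:log} to the three identities
\[ x\cdot\frac1y\cdot\frac yx=1,\qquad(1-x)\cdot\frac1{1-y}\cdot\frac1q=1,\qquad\Bigl(1-\frac xy\Bigr)\cdot\frac1{1-q}\cdot\frac y{1-y}=-1. \]
It shows that
\begin{itemize}
\item $\xi_0$ and $\xi_1$ are logarithmic forms on $C_x'$;
\item $\eta_0$ and $\eta_1$ are logarithmic forms on $C_y'$;
\item $\xi_0-\eta_0$ and $\zeta-\eta_0$ are logarithmic forms on $C_{x/y}'$;
\item $\xi_1-\eta_1$ and $\zeta-\eta_1$ are logarithmic forms on $C_q'$.
\end{itemize}

The classes $[x]$ and $[1-x]$ are linearly independent, so $\xi_1/\xi_0$ is a nonconstant function on $C_x'$. The same goes for $\eta_1/\eta_0$ on $C_y'$. Define nonconstant functions $x'\in\CC(C_x')$ and $y'\in\CC(C_y')$ by
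\[ \xi_1=\frac{x'}{x'-1}\,\xi_0,\qquad\eta_1=\frac{y'}{y'-1}\,\eta_0. \]
By the last two items above, there are $u\in\CC(C'_{x/y})$ and $v\in\CC(C'_q)$ such that
\[ \zeta=u\xi_0+(1-u)\eta_0=v\xi_1+(1-v)\eta_1. \]
The forms $\xi_0$ and $\eta_0$ are linearly independent over $\CC(U')$. Comparing coefficients gives $v=u(1-1/x')$ and $1-v=(1-u)(1-1/y')$. Adding these equations, we find
\[ u=\frac{x'}{x'-y'}. \]
Hence $x'/y'\in\CC(C'_{x/y})$, and so $\dlog x'-\dlog y'=\phi\cdot(\xi_0-\eta_0)$ for some function $\phi$.

Comparing coefficients again gives $\dlog x'=\phi\xi_0$ and $\dlog y'=\phi\eta_0$. So $\phi$ lies in $\CC(C_x')\cap\CC(C_y')=\CC$, and it is nonzero. With $r=1/\phi$ we obtain
\begin{gather*}
\xi_0=r\dlog x',\qquad\xi_1=r\dlog(1-x'),\qquad\zeta=r\dlog(x'-y'),\\
\eta_0=r\dlog y',\qquad\eta_1=r\dlog(1-y').
\end{gather*}
These forms are regular on $U'$, so the five functions on the right are units. Finally, $r\in\QQ_\ell$, because $\xi_0$ and the nonzero class $[x']$ both lie in $H^1(U',\QQ_\ell)$.
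\end{proof}

\subsection{Scaffolds}\label{subsec:scaffold}

Proposition \ref{prp:five} and \eqref{nul:unique} supply the operations $(x,y)\mapsto xy$ and $x\mapsto1-x$, but only for nonconstant and independent arguments. Two auxiliary functions remove these restrictions.

\begin{prp}\label{prp:scaffold}
Let $X$ be a complex variety. Let $R\subset\CC(X)$ be a finitely generated ring containing two independent functions $f_1$ and $f_2$, and let $\Sigma_0\subset R$ be a finite set of nonconstant functions. Then there is a finite set $\Sigma\supset\Sigma_0$ of nonconstant elements of the fraction field of $R$ with the following property.

Suppose that $U\subset X$ is open and that every $f\in\Sigma$ is a tripod function on $U$. Then for any $U'$ and $\alpha$ there are $r\in\QQ_\ell^\times$ and a ring homomorphism
\[ \sigma\colon R_\Sigma=R[f,f^{-1},(1-f)^{-1}:f\in\Sigma]\longrightarrow\OO(U') \]
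such that $\alpha$ transports each $f\in\Sigma$ to $\sigma(f)$ with multiplier $r$.
\end{prp}

We call $\Sigma$ a \emph{scaffold} for $(R,\Sigma_0)$.

\begin{proof}
\emph{A presentation.} The ring $R$ is finitely presented. So there is a finite set $B_1\subset R\smallsetminus\{0\}$, containing $1$, $f_1$, $f_2$ and $\Sigma_0$, such that $R$ has the following presentation. The generators are the elements of $B_1$, with $1$ as unit. The relations have the form $ab=c$ or $a+b=c$, where $c=0$ is allowed in a sum.

We may assume that $a/b$ is nonconstant in every additive relation. Indeed, if $a/b$ is constant, adjoin the generators
\[ e=af_1,\qquad e_1=a+e,\qquad e_2=c+e \]
with these defining relations, taking $e_2=e$ if $c=0$. Then replace $a+b=c$ by $e_1+b=e_2$. The new additive relations have the required form.

Let $B$ consist of $B_1$ together with the quotients $a/c$ and $b/c$, for all additive relations $a+b=c$.

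\emph{The scaffold.} Put $t=f_1^mf_2$ and $u=f_1f_2^m$, and consider the following pairs of functions:
\begin{enumerate}
\item[(I)] $(at,bu)$ for $a,b\in B$;
\item[(II)] $(a,t)$ for nonconstant $a\in B$;
\item[(III)] $(f_1^jf_2,f_1)$ and $(f_1f_2^j,f_2)$ for $0\leq j<m$.
\end{enumerate}
For large $m$, each pair is independent. For (I), the form $\dlog(at)\wedge\dlog(bu)$ is a polynomial in $m$ with leading coefficient $\dlog f_1\wedge\dlog f_2\neq0$. For (II), the form $\dlog a\wedge\dlog t$ vanishes for at most one $m$. The case (III) is clear.

Let $\Sigma$ consist of the members of these pairs and their products. By Proposition \ref{prp:five}, $\alpha$ transports each $f\in\Sigma$ to some $f'$, and $(xy)'=x'y'$ for each pair $(x,y)$. Any two pairs are joined by a chain in which consecutive pairs share a member. So by \eqref{nul:unique}, all the multipliers are equal.

\emph{The homomorphism.} For $a\in B$, define a unit $s(a)=(at)'/t'$ on $U'$. The pairs $(at,u)$ and $(t,au)$ have the same product, so also $s(a)=(au)'/u'$. If $a$, $b$ and $ab$ lie in $B$, then
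\[ s(a)s(b)\,t'u'=(at)'(bu)'=(abtu)'=(abt)'u'=s(ab)\,t'u'. \]
So $s$ respects products. By (II), $s(a)=a'$ for nonconstant $a\in B$. For an additive relation $a+b=c$, \eqref{nul:unique} gives $s(a/c)+s(b/c)=1$, and hence $s(a)+s(b)=s(c)$. Therefore $s$ extends to a ring homomorphism $\sigma\colon R[B_1^{-1}]\to\OO(U')$.

We have $\sigma(f_i)=f_i'$. By induction along (III), $\sigma(f)=f'$ for the monomials occurring there, and in particular for $t$ and $u$. It follows that $\sigma(f)=f'$ for the members of all pairs, and hence for all $f\in\Sigma$. Since $f'$ and $1-f'$ are units, $\sigma$ extends to $R_\Sigma$.
\end{proof}

\section{Euler characteristics on products of tripods}\label{sec:euler}

In this section we show that twisted Betti numbers detect whether a morphism to a smooth closed subvariety of $T^N$ is bijective. Sheaves have complex coefficients and are algebraically constructible. We write $e$ for the Euler characteristic.

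\subsection{Generic Betti numbers}

We embed $T^N$ as a closed subvariety of $\Gm^{2N}$ by the functions $x_j$ and $1-x_j$. By a \emph{character} we mean a character of $\pi_1(\Gm^{2N})$, regarded as a local system of rank one.

\begin{rec}[generic vanishing; \cite{GL,LMW1}]\label{rec:vanishing}
Let $\mathcal P$ be a perverse sheaf on a complex algebraic torus. For all $\chi$ in a dense Zariski open set of characters, the cohomology of $\mathcal P\otimes\chi$, with or without compact supports, is concentrated in degree $0$ and has dimension $e(\mathcal P)$.

Consequently, if $\mathcal K$ is a bounded constructible complex and $\chi$ is generic, then both $H^i(\mathcal K\otimes\chi)$ and $H^i_c(\mathcal K\otimes\chi)$ have dimension $e({}^p\!H^i\mathcal K)$.
\end{rec}

\begin{lem}\label{lem:positive}
A nonzero perverse sheaf on $T^N$ has positive Euler characteristic.
\end{lem}

\begin{proof}
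By Recollection \ref{rec:vanishing}, it is enough to prove the following. For every nonzero bounded constructible complex $\mathcal K$ on $T^N$, the characters $\chi$ with $R\Gamma_c(\mathcal K\otimes\chi)\neq0$ are Zariski dense.

Let $N=1$. A simple perverse sheaf on $T$ is either a skyscraper, or of the form $j_*L[1]$ for a local system $L$ on a dense open subset. In the second case its Euler characteristic is at least the rank of $L$, since $e(T)=-1$. So the claim follows from Recollection \ref{rec:vanishing}.

For $N>1$, let $\pi\colon T\times T^{N-1}\to T^{N-1}$ be the projection, and choose a fiber on which $\mathcal K$ is nonzero. By the case $N=1$ and base change, $R\pi_!(\mathcal K\otimes\chi_1)\neq0$ for a dense set of characters $\chi_1$ of the first factor. Apply the inductive hypothesis to each of these complexes.
\end{proof}

\begin{dfn}
Let $S$ be a separated complex scheme of finite type with a morphism $g\colon S\to T^N$. Its \emph{generic Betti numbers} are
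\[ \gb_i(S)=e({}^p\!H^iRg_*\CC). \]
By Recollection \ref{rec:vanishing}, $\gb_i(S)=b_i(S,g^*\chi)$ for generic $\chi$.
\end{dfn}

\begin{lem}\label{lem:gb}
Let $S\to T^N$ and $S'\to T^N$ have coordinates $x_j$ and $x_j'$. Let $\alpha\colon\Sh(S')\to\Sh(S)$ be an equivalence. Suppose that for some $r\in\QQ_\ell^\times$ we have $\alpha^*[x_j]=r[x_j']$ and $\alpha^*[1-x_j]=r[1-x_j']$ for all $j$. Then $\gb_i(S')=\gb_i(S^\tau)$ for all $i$ and all $\tau\in\Aut(\CC)$.
\end{lem}

\begin{proof}
Write $r=\varepsilon\ell^{a-b}$ with $\varepsilon\in\ZZ_\ell^\times$ and $a,b\geq0$. The group $H^1(S',\ZZ_\ell)$ is torsion-free. So for a character $\chi$ of $\ell$-power order, $\alpha$ pulls back $\chi^{\ell^b}$ on $S$ to $\chi^{\varepsilon\ell^a}$ on $S'$. By \eqref{nul:betti},
\[ b_i(S',\chi^{\ell^a})=b_i(S,\chi^{\ell^b})=b_i(S^\tau,\chi^{\ell^b}). \]
Characters of $\ell$-power order are Zariski dense, so we can choose $\chi$ with both powers generic.
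\end{proof}

\subsection{A criterion for bijectivity}

\begin{prp}\label{prp:bijective}
Let $S\subset T^N$ be a nonempty smooth closed subscheme of pure dimension $d$. Let $g\colon S'\to S$ be a morphism with $\gb_i(S')=\gb_i(S)$ for all $i$. Assume that $S$ is connected or that $g$ is surjective. Then $\CC_S\to Rg_*\CC$ is an isomorphism.

If moreover $g$ is proper, or $S'$ is smooth of pure dimension $d$, then $g$ is bijective.
\end{prp}

\begin{proof}
Since $\CC_S[d]$ is perverse, $\gb_i(S)=0$ for $i\neq d$. By Lemma \ref{lem:positive}, $\mathcal P=Rg_*\CC[d]$ is a nonzero perverse sheaf, and $e(\mathcal P)=e(\CC_S[d])$.

The support of $\mathcal P$ is the closure of $g(S')$. At a general point of a component $W$ of the support, a perverse sheaf is concentrated in degree $-\dim W$. But $\mathcal P$ has nonzero cohomology in degree $-d$ at every point of $g(S')$. Hence $\dim W=d$. Under either assumption, $g(S')$ is therefore dense in $S$.

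So $\CC_S[d]\to\mathcal P$ is nonzero on each connected component of $S$, where its source is simple. It is thus injective. Its cokernel has Euler characteristic $0$, and so vanishes by Lemma \ref{lem:positive}.

If $g$ is proper, it follows that $Rg_!\CC\cong\CC_S$. If $S'$ is smooth of pure dimension $d$, the same follows by Verdier duality. In both cases every fiber of $g$ has the compactly supported cohomology of a point. For a scheme of dimension $m$, the dimension of $H^{2m}_c$ is the number of $m$-dimensional components. So every fiber is a single point.
\end{proof}

\section{Gluing}\label{sec:gluing}

In this section we pass from the dense stratum to the whole variety. The argument is common to all three reconstruction theorems.

\subsection{Atlases}

\begin{dfn}
Let $X$ be a normal variety of positive dimension over a field of characteristic $0$. An \emph{atlas} for $X$ consists of finitely many affine open \emph{charts} $V$, a finite family $\mathcal Z$ of closed subsets, and a finite set $\Sigma_0$ of nonconstant rational functions, subject to the following conditions.
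\begin{enumerate}
\item The complement of each chart belongs to $\mathcal Z$. Each chart has a closed immersion into some $T^N$ with coordinates in $\Sigma_0$.
\item The variety $X$ is covered by \emph{pieces} $S=V\cap Z$, with $V$ a chart and $Z\in\mathcal Z$, that are smooth and of pure dimension.
\item For each chart $V$ and each $Z\in\mathcal Z$, the set $V\cap Z$ is the common zero locus of some elements of $\Sigma_0\cap\OO(V)$.
\end{enumerate}
We also fix a dense affine open $V_0$, contained in every chart, on which all elements of $\Sigma_0$ are regular.

A stratification is \emph{subordinate} to the atlas if the following sets are unions of strata: the members of $\mathcal Z$, and the loci $V\cap\{f=0\}$ and $V\cap\{f=1\}$ for $f\in\Sigma_0\cap\OO(V)$. We also require that every $f\in\Sigma_0$ be a tripod function on the dense stratum.
\end{dfn}

All sufficiently fine stratifications are subordinate to a given atlas.

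\begin{lem}\label{lem:atlas}
Any finite collection of closed subsets and nonconstant rational functions is contained in an atlas.
\end{lem}

\begin{proof}
Let $Z\subset X$ be irreducible and closed, with generic point $\eta$. Choose an affine neighborhood of $\eta$ on which $Z$ is smooth, and nonconstant generators $x_j$ of its coordinate ring. After adding integers to the $x_j$, we have $x_j(\eta)\neq0,1$. Inverting the $x_j(1-x_j)$ gives a chart that contains $\eta$ and meets $Z$ in a piece.

By noetherian induction, finitely many such pieces cover $X$. Finally, enlarge $\Sigma_0$ to achieve (3).
\end{proof}

\subsection{Extension across the strata}

\begin{prp}\label{prp:gluing}
Let $X$ be a normal complex variety with an atlas and a subordinate stratification $P$. Let $(X',P')$ be a stratified normal variety of the same kind, with dense stratum $U'$, and let $\alpha\colon(X',P')\to(X,P)$ be a shape equivalence.

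Suppose given $\tau\in\Aut(\CC)$, $r\in\QQ_\ell^\times$, and a morphism $g\colon U'\to V_0^\tau$, such that $\alpha$ transports each $f\in\Sigma_0$ to $f'=g^*f^\tau$ with multiplier $r$. Then $g$ extends to an isomorphism $X'\cong X^\tau$, and $g^{-1}(Z^\tau)=Z'$ for all $Z\in\mathcal Z$.
\end{prp}

\begin{proof}
Let $h$ be one of the functions $f$ or $1-f$ with $f\in\Sigma_0$, and let $O\subset X$ be a nonempty adapted open subset. Lemma \ref{lem:units}(2) gives the following.
\begin{itemize}
\item[$(*)$] The function $h$ is a unit on $O$ if and only if $h'$ is a unit on $O'$. In that case $\alpha^*[h]=r[h']$ holds on $O'$, and hence on every adapted subset of $O'$.
\end{itemize}

\emph{The morphism extends.} Let $V\subset T^N$ be a chart with coordinates $x_j$. By $(*)$, the functions $x_j'$ define a morphism $V'\to T^N$. It lands in the closed subvariety $V^\tau$, because it does so on $U'$. The open sets $V'$ cover $X'$, and $X^\tau$ is separated. So these morphisms glue to $g\colon X'\to X^\tau$.

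\emph{Zero loci correspond.} Let $f\in\Sigma_0$ be regular on a chart $V$, so that $f'$ is regular on $V'$. Put $O=V\cap\{f\neq0\}$. We claim that
\[ O'=V'\cap\{f'\neq0\}. \]
By $(*)$, $f'$ is a unit on $O'$. Now let $K\subset V\smallsetminus O$ be a cell. It lies in the adapted open set $V\cap\{f\neq1\}$, and $[1-f]$ restricts to $0$ on $K$. By $(*)$ and Lemma \ref{lem:units}(1), $f'$ is constant on the cell $K'$.

Hence the open set $V'\cap\{f'\neq0\}$ is a union of cells. It therefore equals $O_1'$ for some adapted open subset $O_1\subset V$. By $(*)$, $f$ is a unit on $O_1$, so $O_1\subset O$. This proves the claim.

By condition (3) on the atlas, $g^{-1}(Z^\tau)=Z'$ for all $Z\in\mathcal Z$. In particular, $g^{-1}(V^\tau)=V'$ for each chart and $g^{-1}(S^\tau)=S'$ for each piece.

\emph{The morphism is bijective.} By $(*)$ and Lemma \ref{lem:gb}, we have $\gb_i(V')=\gb_i(V^\tau)$ for each chart and $\gb_i(S')=\gb_i(S^\tau)$ for each piece.

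Suppose that $X$ and $X'$ are smooth of the same dimension. Then Proposition \ref{prp:bijective} shows that each $V'\to V^\tau$ is bijective.

Suppose instead that $X$ and $X'$ are proper. A piece containing the generic point of $X$ is a whole chart, so it is connected. Proposition \ref{prp:bijective}, applied to this piece, shows that $g$ is dominant, hence surjective. Then each $S'\to S^\tau$ is proper and surjective, and so bijective by the same proposition.

In both cases $g$ is a bijective morphism onto a normal complex variety. It is an isomorphism by Zariski's Main Theorem.
\end{proof}

\section{The reconstruction theorems}

We now assemble the ingredients. We treat the profinite statements without Galois action first, then the topological ones, and finally the arithmetic one.

\subsection{Geometric reconstruction}

By Lemma \ref{lem:shape}, the following result implies Theorem \ref{lede:geometric}.

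\begin{thm}\label{thm:geometric}
Let $X$ be a normal complex variety of dimension $\geq2$ defined over $\Qbar$. Fix finitely many closed subsets $Z$ and nonconstant rational functions $f$ defined over $\Qbar$. The following holds for all sufficiently fine $P$.

Let $\alpha\colon(X',P')\to(X,P)$ be a shape equivalence, with $X'$ normal and of the same kind as $X$. Then there are $\tau\in\Aut(\CC)$, $r\in\QQ_\ell^\times$, and an isomorphism $g\colon X'\cong X^\tau$. Moreover, $g(Z')=Z^\tau$ for each given $Z$, and $\alpha$ transports each given $f$ to $g^*f^\tau$ with multiplier $r$.
\end{thm}

\begin{proof}
Choose a number field $k_0$, a model of $X$ over $k_0$, and an atlas over $k_0$ that contains the given data (Lemma \ref{lem:atlas}). Let $A$ be the coordinate ring of $V_0$ over $k_0$. Choose a finitely generated subring $R\subset A$ that contains $\Sigma_0$ and satisfies $R\otimes\QQ=A$. Since $\dim X\geq2$, the ring $R$ contains two independent functions.

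Let $\Sigma$ be a scaffold for $(R,\Sigma_0)$. Let $P$ be subordinate to the atlas, and so fine that every element of $\Sigma$ is a tripod function on the dense stratum $U$.

The shape equivalence gives an isomorphism $\pih(U')\cong\pih(U)$. So Proposition \ref{prp:scaffold} yields a multiplier $r$ and a ring homomorphism $\sigma\colon A\to\OO(U')$. The elements of $\sigma(k_0)$ are algebraic over $\QQ$, hence constant. Extend $\sigma|_{k_0}$ to $\tau\in\Aut(\CC)$. Then $\sigma$ defines a morphism $g\colon U'\to V_0^\tau$ with $g^*f^\tau=\sigma(f)$, and Proposition \ref{prp:gluing} applies.
\end{proof}

\begin{thm}\label{thm:open}
Let $X$ be a complex variety of dimension $n\geq2$ defined over $\Qbar$. Then $X$ contains a smooth dense affine open subset $U$ with the following property. Every smooth quasiprojective complex variety $U'$ of dimension $n$ with $\Sh(U')\simeq\Sh(U)$ is isomorphic to a Galois conjugate of $U$.
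\end{thm}

\begin{proof}
Choose a smooth dense affine open $\Spec A$ in a model of $X$ over a number field $k_0$. Choose a finite set $\Sigma_0$ of nonconstant generators of the $k_0$-algebra $A$, and choose $R$ and $\Sigma$ as in the previous proof. Let $U$ be the base change to $\CC$ of $\Spec(R_\Sigma\otimes\QQ)$. It is open in $X$, and the functions in $\Sigma$ embed it as a closed subvariety of $T^\Sigma$.

As before, Proposition \ref{prp:scaffold} gives a morphism $g\colon U'\to U^\tau$ such that each $f\in\Sigma$ is transported to $g^*f^\tau$, with a common multiplier. By Lemma \ref{lem:gb} and Proposition \ref{prp:bijective}, $g$ is bijective. It is therefore an isomorphism.
\end{proof}

\subsection{Topological rigidity}

To control $\tau$, we place a Belyi map inside the stratification.

\begin{rec}\label{rec:groups}
We use the following standard facts.
\begin{enumerate}
\item Let $O\to C$ be a surjective morphism from a smooth variety to a smooth curve. Assume that the general fiber is connected, and that every fiber contains a point at which the morphism is smooth. Then $\pi_1(O)\to\pi_1(C)$ is surjective with finitely generated kernel \cite[Lemma 1.5]{Nor}.
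\item In a free group, roots are unique, and a finitely generated normal subgroup of infinite index is trivial. An automorphism of the free group of rank $2$ that acts trivially on the abelianization is inner \cite[Chapter I]{LS}.
\end{enumerate}
\end{rec}

\begin{thm}\label{thm:topological}
Let $X$ be a normal complex variety of dimension $\geq2$ defined over $\Qbar$. The following holds for all sufficiently fine $P$. If $X'$ is normal and of the same kind as $X$, and $\Exit(X'/P')\simeq\Exit(X/P)$, then $X'$ is isomorphic to $X$ or to its complex conjugate.
\end{thm}

\begin{proof}
\emph{The auxiliary data.} Let $X$ be defined over the number field $\QQ(c_0)$. By Belyi's theorem \cite{Bel}, there is a finite map $\beta\colon\PP^1\to\PP^1$ over $\Qbar$, unramified over $T$, such that $\Delta=\beta^{-1}\{0,1,\infty\}$ contains $0$, $1$, $\infty$ and $c_0$. Put $C=\PP^1\smallsetminus\Delta$.

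Embed a smooth dense affine open subset of $X$ in an affine space, over $\Qbar$. Let $w$ and $z$ be the rational functions given by two general pencils of hyperplane sections, also defined over $\Qbar$. Let $O_w$ be the open part of this affine subset on which $w$ is defined and takes values in $T$. Let $O_z$ be the open part on which $z$ is defined and takes values in $C$.

The morphisms $w\colon O_w\to T$ and $z\colon O_z\to C$ satisfy the hypotheses of Recollection \ref{rec:groups}(1). Indeed, their general fibers are irreducible by Bertini's theorem, and every member of either pencil is smooth near a transverse base point. The same holds for their conjugates.

The functions $w$ and $z$ are independent. After composing $w$ with a general Möbius transformation, the locus $\{w=\beta(z)\}$ in $O_w\cap O_z$ therefore has an irreducible component $D$ that dominates $C$.

Apply Theorem \ref{thm:geometric} to the complements of $O_w$ and $O_z$, the closure of $D$, and the functions $w$ and $z-c$ for $c\in\Delta\smallsetminus\{\infty\}$. We may then identify $X'$ with $X^\tau$. By Lemma \ref{lem:shape}(3), we have compatible homotopy equivalences
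\[ \alpha\colon O_w^\tau\to O_w,\qquad\alpha\colon O_z^\tau\to O_z,\qquad\alpha\colon D^\tau\to D. \]
By Lemma \ref{lem:units}(2), they multiply the classes of $w$, $1-w$ and $z-c$ by $r$. Below, homomorphisms of fundamental groups are taken up to conjugation.

\emph{Descent to the curves.} The image of $\ker(w^\tau_*)$ under $w_*\alpha_*$ is a finitely generated normal subgroup of $\pi_1(T)$. It is killed by $[w]$ and $[1-w]$, so it has infinite index. It is therefore trivial.

By symmetry, $\alpha_*$ identifies the kernels of $w^\tau_*$ and $w_*$. It descends to an automorphism $\gamma$ of $\pi_1(T)$ that acts on $H^1(T,\ZZ)$ by $r$. Hence $r=\pm1$.

Replacing $X'$ by its complex conjugate changes the sign of $r$. So we may assume that $r=1$, and then $\gamma$ is inner. In the same way, $\alpha_*$ descends to an isomorphism $h\colon\pi_1(C^\tau)\to\pi_1(C)$ with
\[ h^*[z-c]=[z-\tau(c)]\qquad\text{for all }c\in\Delta\smallsetminus\{\infty\}. \]

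\emph{Comparison of dessins.} On $\pi_1(D^\tau)$ we have
\[ \beta_*h\,z^\tau_*=\beta_*z_*\alpha_*=w_*\alpha_*=w^\tau_*=\beta^\tau_*z^\tau_*. \]
The image of $z^\tau_*$ has finite index in $\pi_1(C^\tau)$, because $D^\tau$ dominates $C^\tau$. By uniqueness of roots, $\beta_*h=\beta^\tau_*$.

So $h$ is induced by an isomorphism $m\colon C^\tau\to C$ of finite étale covers of $T$. This is a Möbius transformation with $m^*[z-c]=[z-\tau(c)]$. Taking residues shows that $m(\tau(c))=c$ for all $c\in\Delta$. Since $0,1,\infty\in\Delta$, the map $m$ is the identity. Hence $\tau(c_0)=c_0$, and $X^\tau\cong X$.
\end{proof}

The converse completes the proof of Theorem \ref{lede:topological}.

\begin{thm}\label{thm:converse}
Let $(X,P)$ be a stratified normal proper complex variety. Then there is a stratified normal proper variety $(X',P)$ defined over $\Qbar$ with $\Exit(X'/P)\simeq\Exit(X/P)$.
\end{thm}

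\begin{proof}
Spread out $(X,P)$ to a proper stratified family over a $\Qbar$-variety $B$, so that $(X,P)$ is the fiber over a complex point lying above the generic point of $B$. After shrinking $B$, every fiber is a stratified normal variety.

Choose a Whitney stratification of the family, defined over $\Qbar$ and refining the given one, and shrink $B$ again. By Thom's isotopy lemma, the family is then topologically locally trivial, compatibly with the strata \cite[Corollaire 5.1]{Ver}. Since $B(\CC)$ is connected, we can take for $X'$ the fiber over any point of $B(\Qbar)$.
\end{proof}

\subsection{Arithmetic reconstruction}\label{subsec:arithmetic}

Let $k$ be \emph{sub-$p$-adic}, that is, a subfield of a finitely generated extension of $\QQ_p$. Fix an embedding $\bar k\subset\CC$. With the Galois action available, Mochizuki's theorem takes the place of Proposition \ref{prp:five}.

\begin{rec}[{\cite[Theorem A]{Moc}}]\label{rec:mochizuki}
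Let $U'$ be a smooth $k$-variety. Every open homomorphism $\pih(U')\to\pih(T_k)$ over $G_k$ is induced, up to conjugation, by a dominant morphism $U'\to T_k$.
\end{rec}

\begin{nul}\label{nul:kummer}
The Kummer map $\kappa\colon\OO(U')^\times\to H^1(\pih(U'),\hat\ZZ(1))$ is injective. Indeed, $\OO(U')^\times/k^\times$ is free abelian, and no element of $k^\times$ other than $1$ is an $n$-th power for all $n$.
\end{nul}

\begin{thm}\label{thm:arithmetic}
Let $X$ be a normal $k$-variety of positive dimension. The following holds for all sufficiently fine $P$. Let $(X',P')$ be a stratified normal $k$-variety of the same kind. Then every equivalence $\Gal(X'/P')\simeq\Gal(X/P)$ over $BG_k$ determines an isomorphism of $k$-varieties $g\colon X'\cong X$. If the equivalence is induced by an isomorphism of stratified $k$-varieties, then $g$ is that isomorphism.
\end{thm}

\begin{proof}
Choose an atlas over $k$. Choose a finite set $B\subset\OO(V_0)\smallsetminus\{0\}$, containing $1$ and $\Sigma_0$, such that the $k$-algebra $\OO(V_0)$ is presented by the generators $B$, with $1$ as unit, and by relations of the following three forms:
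\begin{itemize}
\item $ab=c$;
\item $a=\lambda b$ with $\lambda\in k^\times$;
\item $a+b=c$ with $a/b$ nonconstant.
\end{itemize}
This is possible because an additive relation with $a/b$ constant follows from relations of the second form.

Let $\Sigma$ consist of the nonconstant elements of $B$ and the quotients $a/c$ from the additive relations. Let $P$ be subordinate to the atlas, and so fine that every element of $\Sigma$ is a tripod function on the dense stratum $U$.

By Lemma \ref{lem:shape}(2), an equivalence over $BG_k$ gives an isomorphism $\alpha\colon\pih(U')\to\pih(U)$ over $G_k$. For $f\in\Sigma$, the homomorphism $f_*\alpha$ is open. By Recollection \ref{rec:mochizuki}, there is a tripod function $f'$ on $U'$ with
\[ \alpha^*\kappa(f)=\kappa(f'),\qquad\alpha^*\kappa(1-f)=\kappa(1-f'). \]
For $\lambda\in k^\times$ put $\lambda'=\lambda$, so that $\alpha^*\kappa(\lambda)=\kappa(\lambda')$.

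By \eqref{nul:kummer}, every multiplicative relation among the elements $f$, $1-f$ and $\lambda$ also holds among the elements $f'$, $1-f'$ and $\lambda$. So $b\mapsto b'$ respects the relations of the first two forms. For a relation $a+b=c$, put $f=a/c$. Then $a'=f'c'$ and $b'=(1-f')c'$, so $a'+b'=c'$. We obtain a $k$-morphism $g\colon U'\to V_0$ with $g^*f=f'$ for all $f\in\Sigma_0$.

Now base change to $\CC$. Profinite étale homotopy types do not change on passing from $\bar k$ to $\CC$. So Lemma \ref{lem:shape}(2) provides a shape equivalence, and it transports each $f\in\Sigma_0$ to $g^*f$ with multiplier $1$. By Proposition \ref{prp:gluing} with $\tau=\mathrm{id}$, the rational map $g$ becomes an isomorphism $X'_\CC\cong X_\CC$. It is therefore an isomorphism over $k$.

The last assertion follows from \eqref{nul:kummer}, since $g$ is determined by the functions $g^*f$ for $f\in\Sigma_0$.
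\end{proof}

\end{document}
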